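\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hq}{/\!\!/}
\newcommand{\Mob}{\textup{M\"ob}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}

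\title[The space of metrics with positive isotropic curvature]{The homotopy type of the space of metrics with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the weak homotopy type of the space of metrics with positive isotropic curvature on every closed manifold of dimension $n\geq4$ with virtually torsion-free fundamental group. It is that of the space of Kleinian structures with large translation lengths. For a connected sum of $k\geq 2$ copies of $\bS^{n-1}\times\bS^1$, this gives a finite-dimensional model, which contains the rational cohomology of $\Out(F_k)$ in a range of degrees. The moduli space of such a sum is path-connected, but in general not contractible.

The proof deforms families of metrics along singular Ricci flows, in a way that retains all long necks of the initial data.
\end{abstract}

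\maketitle
\tableofcontents

\section{Introduction}

We describe the space of all metrics with positive isotropic curvature on a closed manifold. A metric in dimension $n\geq4$ has \textbf{positive isotropic curvature (PIC)} if
\[
Z:=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
\]
for every orthonormal four-frame. This condition goes back to Micallef and Moore~\cite{MM}. We write $\cR(M)$ for the space of PIC metrics on $M$, with the $C^\infty$ topology.

A locally conformally flat (LCF) manifold is \textbf{Kleinian} if the developing map from its universal cover to $\bS^n$ is injective. Its holonomy takes values in the M\"obius group $\Mob$, which is the isometry group of $\bH^{n+1}$. Its \textbf{systole} is the infimum of the translation lengths in $\bH^{n+1}$ of the elements of infinite order in the fundamental group. Let $\cS_L(M)\subset\cR(M)$ consist of the Kleinian metrics with systole at least $L$. Our main result is the following.

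\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq4$ whose fundamental group has a torsion-free subgroup of finite index. For every sufficiently large $L$, the inclusion $\cS_L(M)\to\cR(M)$ is a weak homotopy equivalence.
\end{theorem}

Up to diffeomorphisms and a convex set of conformal factors, an element of $\cS_L(M)$ is determined by finitely many matrices. Theorem~\ref{thm:main} therefore reduces the study of $\cR(M)$ to a finite-dimensional problem. When $\cR(M)$ is nonempty, the hypothesis on $\pi_1(M)$ is automatic for $n=4$~\cite{CTZ} and for $n=5,6$~\cite{CW}. A preprint of Huang~\cite{Hu1}, combined with the pinching estimate of~\cite{BT}, gives it in the remaining dimensions. We do not use these facts.

The question of which manifolds carry a PIC metric has been studied through Ricci flow with surgery. Dimension four is due to Hamilton, Chen--Zhu, and Chen--Tang--Zhu~\cite{Ham,CZ,CTZ}. Brendle~\cite{B19} treated dimensions $n\geq12$, and his pinching estimate was extended by Chen~\cite{Che} and Cho~\cite{Cho}. Brendle and Tsiamis~\cite{BT} have now established it for all $n\geq5$.

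Much less is known about the space $\cR(M)$. Chen and Huang~\cite{CH} proved that $\cR(M)/\Diff(M)$ is path-connected for certain four-manifolds, following the work of Marques~\cite{Ma} on positive scalar curvature in dimension three. Families of quarter-pinched metrics, whose flows have no neckpinches, were treated in~\cite{FGKO}. Bamler and Kleiner~\cite{BK19} proved that the space of metrics of positive scalar curvature on a closed orientable three-manifold is empty or contractible, and they suggested that their method should apply to PIC. Haslhofer~\cite{Has} supplied the uniqueness and stability of singular Ricci flows in higher dimensions, and suggested that the moduli space of PIC metrics is likewise contractible or empty.

To illustrate the theorem, let $W_k$ be the connected sum of $k\geq2$ copies of $\bS^{n-1}\times\bS^1$. Let $\Diff^\sharp(W_k)$ be the kernel of $\Diff(W_k)\to\Out(F_k)$. Let $\Hom\simeq SO(n+1)^k$ be the space of orientation-preserving representations $F_k\to\Mob$. Let $\Hom_L\subset\Hom$ consist of those for which every nontrivial element has translation length at least $L$. We write $\hq$ for homotopy quotients.

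\begin{corollary}\label{cor:graphs}
The following statements hold for $n\geq4$, $k\geq2$, and $L$ sufficiently large.
\begin{enumerate}[(i)]
\item The space $\cR(W_k)\hq\Diff^\sharp(W_k)$ is weakly equivalent to $\Hom_L\hq\Mob$, and the inclusion $\Hom_L\to\Hom$ is $(n-1)$-connected.
\item The space $\cR(W_k)\hq\Diff(W_k)$ is path-connected. Its fundamental group is an extension of $\Out(F_k)$ by $(\mathbb Z/2)^{k+1}$. Its rational cohomology contains $H^j(\Out(F_k);\bQ)$ for $j\leq n-1$.
\item The moduli space $\cR(W_k)/\Diff(W_k)$ is path-connected. For $k=4$ and $n\geq5$, it is not contractible.
\end{enumerate}
\end{corollary}

Descriptions by graphs of a similar kind are known for the diffeomorphism groups of three-dimensional handlebodies~\cite{Gi}. We do not know whether the condition on the systole can be omitted from Theorem~\ref{thm:main}.

\subsection{Strategy of the proof}

Let $\cR_b(M)$ consist of the metrics with $|{\Rm}|\leq b$, injectivity radius at least $1/b$, and $Z\geq1/b$. No bound on the volume or diameter is imposed. Our main technical result is the following.

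\begin{theorem}\label{thm:technical}
Let $M$ be a closed manifold whose components have torsion-free fundamental groups. Let $b,L>0$, and let $\cK\subset\cR_b(M)$ be compact. There is a continuous map $H:\cK\times[0,1]\to\cR(M)$ with $H(g,0)=g$ and $H(g,1)\in\cS_L(M)$, with the following properties.
\begin{enumerate}[(i)]
\item Every isometry of $g$ is an isometry of $H(g,u)$.
\item If $g$ is locally a round cylinder, then $H(g,u)$ is obtained from $g$ by shrinking the spherical factor.
\item There is $r_*=r_*(n,b,L)>0$, and for all $a,\ve>0$ there is $\tau=\tau(n,b,L,a,\ve)$, such that the following holds. If $g\in\cK$ contains an isometric copy of the unit cylinder $\bS^{n-1}\times[-\tau,\tau]$, then on $\bS^{n-1}\times[-a,a]$ each metric $H(g,u)$ is $\ve$-close in $C^{\lfloor1/\ve\rfloor}$ to $dz^2+r^2g_{\bS^{n-1}}$ for some $r\in[r_*,1]$.
\end{enumerate}
\end{theorem}

We construct $H$ by backward induction in time along the singular Ricci flow. This scheme is taken from Bamler and Kleiner~\cite{BK19}, as are the ideas of rounding the regions of high curvature and of standardizing the deformation near Bryant tips. Our implementation is different. Each step is a canonical local formula, so the construction needs no triangulation of the parameter space, and it is equivariant.

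The existence of $H$ gives surjectivity on homotopy groups. Injectivity is the main difficulty, because Ricci flow does not preserve conformal flatness, and so $H$ moves $\cS_L(M)$ out of itself. We show that a Kleinian manifold of large systole has a canonical system of necks, which cuts it into simply connected pieces and can be stretched indefinitely within $\cS_L(M)$. Since $\tau$ does not depend on $\cK$, the stretched necks survive the deformation $H$. The path can then be made conformally flat one piece at a time.

Section~\ref{sec:prelim} collects the background. Sections~\ref{sec:rounding} and~\ref{sec:cap} contain two local constructions, which we use in Section~\ref{sec:flatten} to prove Theorem~\ref{thm:technical}. Section~\ref{sec:necks} treats the necks of Kleinian manifolds. In Section~\ref{sec:proof}, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:graphs}.

\section{Preliminaries}\label{sec:prelim}

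We write $R$ for the scalar curvature and put $\rho=R^{-1/2}$. A construction is \textbf{canonical} if it commutes with isometries and is continuous under smooth convergence of its data.

\subsection{Singular Ricci flows}

A \textbf{model} is a time-slice of one of four ancient solutions: the round $\bS^n$, the round $\bS^{n-1}\times\bR$, the Bryant soliton, or Perelman's oval. The models are rotationally symmetric, hence LCF. They are PIC and satisfy $\partial_tR\geq0$. All but the cylinder have positive curvature operator. The pointed models with $R=1$ at the base point form a compact set; see~\cite{BN,BDNS}.

A point $x$ of $(N,g)$ is \textbf{$\delta$-standard} if $(N,R(x)g,x)$ is $\delta$-close to such a pointed model, in $C^{\lfloor1/\delta\rfloor}$ on the ball of radius $1/\delta$.

A Ricci flow spacetime $\cM$ has time-slices $(\cM_t,g_t)$ and a time vector field, whose integral curves are called worldlines~\cite{KL}. We use the following known results.

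\begin{theorem}\label{thm:singular}
Let $M$ be as in Theorem~\ref{thm:technical}. Each $g\in\cR_b(M)$ is the initial time-slice of a Ricci flow spacetime $\cM^g$ with the following properties.
\begin{enumerate}[(i)]
\item Isometries of initial time-slices extend to isomorphisms of spacetimes.
\item If $g_i\to g$, there are time-preserving diffeomorphisms between open subsets of $\cM^g$ and $\cM^{g_i}$, extending the identity of $M$, under which the metrics and time vector fields converge smoothly. Their domains and images contain any given set $\{R\leq C\}$ for large $i$.
\item The time-slices are PIC, satisfy $|{\Rm}|\leq C(n,b)R$, and are empty after a time $T(n,b)$. The sets $\{R\leq C\}\subset\cM^g$ are compact.
\item For each $\delta>0$ there is $r_0=r_0(n,b,\delta)>0$ such that a point is $\delta$-standard if it has $\rho\leq r_0$, or if its component in the time-slice has diameter at most $r_0$.
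\end{enumerate}
\end{theorem}

The spacetime is the limit, in the sense of Kleiner and Lott~\cite{KL}, of the flows with surgery constructed in~\cite{CZ} for $n=4$ and in~\cite{B19,BT} for $n\geq5$; see~\cite[\S1]{Has}. Properties (i) and (ii) are the uniqueness and stability theorems of~\cite{Has}, which extend~\cite{BK22}. Property (iii) is inherited from the flows with surgery.

Property (iv) combines the noncollapsing and canonical neighborhood theorems with the classification of $\kappa$-solutions~\cite{BN,BDNS}. The constants in those theorems depend on the initial metric only through its pinching and its local geometry; compare~\cite{Hu2}, where the construction is carried out on noncompact manifolds. No quotients of models occur. Indeed, the components of a flow with surgery are connected summands of $M$, so they have torsion-free fundamental groups, while quotient necks are incompressible~\cite[Theorem A.1]{B18}.

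We record three standard consequences, valid at a $\delta$-standard point $x$ of $\cM^g$ when $\delta$ is small. First, $|\partial_t\rho^2|\leq C(n)$. Second, $R$ varies by a factor of at most $C(n,A)$ on $B(x,A\rho(x))$. Third, as $R(x)\to\infty$, the flow is close to a model flow on backward parabolic neighborhoods of any fixed rescaled size. For the third, note that the models have $\partial_tR\geq0$. Hence a blow-up limit exists for all earlier times, and it is a $\kappa$-solution.

\subsection{Conformal geometry}

\begin{lemma}\label{lem:convex}
Fix a metric $g$. The positive functions $w$ for which $w^2g$ is PIC form a convex cone. This cone is stable under adding a function $w'$ for which $w'^2g$ is flat. It is also stable under $(w_1,w_2)\mapsto m(w_1,w_2)$, whenever $m$ is smooth, positive, concave, nondecreasing, and homogeneous of degree one.
\end{lemma}

\begin{proof}
If a four-frame spans the plane $E$, then
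\[
w^3Z(w^2g)=Z(g)\,w-2\operatorname{tr}_E\nabla^2w-4\,|dw|_{E^\perp}^2/w.
\]
Call the right-hand side $\mathcal L(w)$. The function $|dw|^2_{E^\perp}/w$ is convex and homogeneous of degree one in $(w,dw)$. Hence $\mathcal L(m(w_1,w_2))\geq \partial_1m\,\mathcal L(w_1)+\partial_2m\,\mathcal L(w_2)$. All assertions follow.
\end{proof}

Let $P$ be the Schouten tensor. The tractor connection~\cite{BEG} on $\bR\oplus T^*N\oplus\bR$ is
\[
\nabla(\sigma,\mu,\nu)=(d\sigma-\mu,\ \nabla\mu+\nu g+\sigma P,\ d\nu-P(\mu)).
\]
It preserves the Lorentzian form $2\sigma\nu+|\mu|^2$, and it is flat exactly when $g$ is LCF.

Suppose that $g$ is LCF and $N$ is simply connected. The parallel sections form a Lorentzian vector space $(V,q)$, and the evaluation maps $\ev_x$ are isometries. Put
\begin{equation}\label{eq:Y}
Y(x)=\ev_x^{-1}(0,0,1),\qquad X(x)=\ev_x^{-1}(1,0,0).
\end{equation}
Then $Y$ takes values in the light cone, $Y^*q=g$, and $q(X,Y)=1$. If $(\sigma,\mu,\nu)$ is parallel and null, then $\sigma^{-2}g$ is flat where $\sigma\neq0$.

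Conversely, every spacelike immersion of $N$ into the light cone induces an LCF metric. A map $Y'$ close to $Y$ can be moved into the light cone by adding a unique small multiple of $X$, or of a field close to $X$. We call this \textbf{correcting} $Y'$.

\begin{lemma}\label{lem:patch}
Let $N$ be compact and simply connected, possibly with boundary. Let $\chi:N\to[0,1]$ be smooth. For LCF metrics $g_0,g_1$ close to a given LCF metric, there is a canonical LCF metric $[g_0,g_1]_\chi$. It equals $g_i$ on the interior of $\{\chi=i\}$, and it equals $g_0$ if $g_0=g_1$.
\end{lemma}

\begin{proof}
Let $I_0:V_1\to V_0$ be the average of $\ev_{0,x}^{-1}\circ\ev_{1,x}$ with respect to the volume of $g_0$. The map $I_0^*I_0$ is close to the identity, and $I=I_0(I_0^*I_0)^{-1/2}$ is an isometry. Correct $(1-\chi)Y_0+\chi IY_1$ and take the induced metric.
\end{proof}

A \textbf{conformal neck of length $\ell$} is an open set conformal to $\bS^{n-1}\times(-\ell/2,\ell/2)$. In $\bS^n$ it is a round annulus, and $\ell$ is the distance between the two hyperplanes of $\bH^{n+1}$ spanned by its boundary. The next lemma is a form of Klein's combination theorem.

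\begin{lemma}\label{lem:combine}
Cut an LCF manifold $N$ along a locally finite family of disjoint spheres, each the middle sphere of a conformal neck of length at least $L$. If every piece is Kleinian with systole at least $L$, then so is $N$. Compact simply connected pieces are always Kleinian.
\end{lemma}

\begin{proof}
A compact simply connected piece can be filled in with round balls, and the result is conformal to $\bS^n$ by Kuiper's theorem~\cite{Ku}.

The universal cover of $N$ is a tree of universal covers of pieces. Each of these develops injectively, and its boundary spheres cut off disjoint round balls from its image. The adjacent pieces develop into these balls. By induction along the tree, the developing map is injective.

Let $\gamma\in\pi_1(N)$ have infinite order. If $\gamma$ fixes a vertex of the tree, its translation length is at least $L$ by hypothesis. Otherwise $\gamma$ translates along a line in the tree. Take a lifted neck on this line, bounded by round balls $B^-\subset B^+$. After possibly inverting $\gamma$, we have $\gamma B^+\subset B^-$. So the axis of $\gamma$ crosses both bounding hyperplanes within one period, and the translation length is at least $L$.
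\end{proof}

\section{Rounding the regions of high curvature}\label{sec:rounding}

We use Hamilton's normal necks~\cite[\S C2]{Ham}. For a small $\ve_0(n)$, every $\ve_0$-neck has a parametrization by spheres of constant mean curvature, which is unique up to isometries of the cylinder. It is obtained from the implicit function theorem and depends continuously on the metric. On a rotationally symmetric neck, it is the symmetric parametrization. Thus a neck carries a canonical local action of $O(n)$. We call the orbits \textbf{leaves}.

As in~\cite{BDNS}, a \textbf{tip} is a critical point of $R$ at which $\Ric>\frac1{2n}Rg$. The Bryant soliton has exactly one tip, and it is a nondegenerate maximum of $R$.

\begin{proposition}\label{prop:round}
There are constants $\delta_0,A$ depending only on $n$, and a canonical operation $\Pi_0$ commuting with scaling, with the following properties. For a Riemannian manifold $(N,g)$, the metric $\Pi_0(g)$ is defined and LCF near every $\delta_0$-standard point $x$. There it depends only on the restriction of $g$ to $B(x,A\rho(x))$. Moreover, $\Pi_0(g)=g$ if $g$ is a model.
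\end{proposition}

\begin{proof}
Choose $A_0$ so large that in the Bryant soliton, all points at rescaled distance at least $A_0$ from the tip are centers of $\frac12\ve_0$-necks. For a component $N'$ of $N$, put
\[
e(N')=\operatorname{diam}(N')\sup\nolimits_{N'}\sqrt R\in(0,\infty].
\]
By compactness of the pointed models, there is $E$ with the following property. If $e(N')\geq E$ and $\delta_0$ is small, then each $\delta_0$-standard point of $N'$ has a large neighborhood close to a cylinder or to the Bryant soliton.

\smallskip\noindent\textbf{Components with $e\geq E$.}
At distance more than $\frac32A_0\rho(p)$ from all tips $p$, average $g$ over the local action of $O(n)$. On $B(p,4A_0\rho(p))$, average $g$ over the action of $O(T_pN)$ in normal coordinates. Both averages are rotationally symmetric, hence LCF. Join them by Lemma~\ref{lem:patch} on the annulus $2A_0\leq d(p,\cdot)/\rho(p)\leq3A_0$, using a fixed radial cutoff.

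\smallskip\noindent\textbf{Components with $e\leq2E$.}
Such a component, if it has a standard point, is close to a member of a compact family of models on $\bS^n$. Scale it to unit volume. Consider the tractor connection Laplacian, formed with the definite fiber metric $\sigma^2+|\mu|^2+\nu^2$. On a model, its kernel has dimension $n+2$. On a nearby metric, let $V$ be the span of the first $n+2$ eigensections. The maps $\ev_x$ on $V$ are isomorphisms. Let $q$ be the average over $x$ of the Lorentzian forms pulled back by them. Define $X,Y$ by~\eqref{eq:Y}, correct $Y$, and take the induced metric.

\smallskip
For $E\leq e\leq2E$, join the two results by Lemma~\ref{lem:patch}, with $\chi$ a constant depending continuously on $e$. Each operation is canonical and fixes the models. Each is defined when $\delta_0$ is small, by compactness. Finally, $\min\{e,2E\}$ is determined by a ball of bounded rescaled radius, so the construction is local.
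\end{proof}

By continuity and compactness, $\Pi_0(g)$ is arbitrarily close to $g$ near a $\delta$-standard point, at the scale $\rho$, when $\delta$ is small. In particular, all convex combinations of $g$ and $\Pi_0(g)$, with coefficients controlled at that scale, are PIC there.

\section{Standardizing a family of metrics on a cap}\label{sec:cap}

Let $B'=\{|x|\leq1\}\subset B''=\{|x|<e\}\subset\bR^n$, and put $z=\log|x|$. A \textbf{cap} is a PIC metric $\bar g=\bar w^2|dx|^2$ near $\overline{B''}$, with $\bar w(0)=1$ and $d\bar w(0)=0$, which is nearly cylindrical on the collar $0\leq z\leq1$. By this we mean that the first two derivatives of $\log(|x|\bar w)$ on the cylinder $\bS^{n-1}\times[0,1]$ are less than a small dimensional constant.

The next proposition is modeled on the parametrized Gromov--Lawson construction~\cite{Cher} and on the connected sums of~\cite{MW}. It involves three parameters, which allow the operation to be switched on and off within a family.

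\begin{proposition}\label{prop:cap}
Consider a compact $O(n)$-invariant family of pairs $(\bar g,h)$, where $\bar g$ is a cap and $h$ is PIC near $\overline{B''}$, which contains the pairs $(\bar g,\bar g)$. There are PIC metrics $h^{v,\alpha,\gamma}$, defined for $(v,\alpha,\gamma)\in[0,1]^3$ subject to
\begin{equation}\label{eq:admissible}
\alpha>0\ \Rightarrow\ h=\bar g\text{ on }B'',\qquad\quad \alpha<1\text{ and }\gamma>0\ \Rightarrow\ v=1,
\end{equation}
which depend continuously and $O(n)$-equivariantly on all data and have the following properties.
\begin{enumerate}[(i)]
\item We have $h^{v,\alpha,\gamma}=h$ near $\partial B''$, and everywhere if $v=0$.
\item If $h$ is LCF, then $h^{v,\alpha,\gamma}$ is conformal to the pullback of $h$ by a diffeomorphism supported in $B''$.
\item If $\alpha=1$ or $v=\gamma=1$, then $h^{v,\alpha,\gamma}=\bar g$ on $B'$.
\item There is a canonical path of PIC metrics from $\bar g$ to $\bar g^{v,\alpha,\gamma}$. It is constant near $\partial B''$, constant if $v=0$, and constant on $B'$ in the situation of (iii).
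\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: a small ball.}
Transport the tractor $(1,0,0)$ of $h$ along rays from the origin, and let $\sigma$ be its first component. Let $F$ be the normal coordinate chart of $\sigma^{-2}h$ at $0$ with $dF(0)=h(0)^{1/2}$. Then $F_*h=|dx|^2+O(|x|^2)$. If $h$ is LCF, then $F_*h$ is conformal to $|dx|^2$. If $h=\bar g$, then $\sigma=\bar w$ and $F$ is the identity.

The maps $(1-t)\,\mathrm{id}+tF$ are embeddings on a ball of uniform size. Cutting off their generating vector field gives an isotopy supported in $B'$. It moves $h$ to a metric $h'$ which equals $F_*h$ near $0$.

Choose a radial cutoff $\psi_\eta$ which equals $1$ for $|x|\leq\eta^2$, vanishes for $|x|\geq\eta$, and satisfies $|x|\,|d\psi_\eta|+|x|^2|\nabla^2\psi_\eta|\leq C/|\log\eta|$. As $\eta\to0$, the curvature of $h'+t\psi_\eta(\bar g-h')$ on $\{|x|\leq\eta\}$ differs by $o(1)$ from a convex combination of the curvatures of $h'$ and $\bar g$ at $0$. So these metrics are PIC for small $\eta$. If $h$ is LCF, they are conformal to $h'$.

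Concatenating the two deformations gives PIC metrics $A_v(h)$, $0\leq v\leq1$. They satisfy $A_0(h)=h$ and $A_v(\bar g)=\bar g$, and $A_1(h)=\bar g$ for $|x|\leq\eta^2$.

\smallskip\noindent\textbf{Step 2: enlarging the ball.}
Fix a smooth function $\beta:\bR\to[0,1]$ supported in $(0,1)$ and equal to $1$ on an interval. For $0\leq s<1$, define $\zeta(z)$ by $\zeta'=(1-s\beta)^{-1}$ and $\zeta(1)=1$. Let $\varphi_s$ be the radial diffeomorphism $z\mapsto\zeta(z)$. On $B'$ it is $x\mapsto e^{-\ell}x$, where $\ell=\ell(s)\to\infty$ as $s\to1$. We need two conformal modifications of the pullbacks by $\varphi_s$.

First, put
\[
\bar g_s=(|x|\bar w)^2\,(\zeta'(z)^2dz^2+g_{\bS^{n-1}})=:w_{2,s}^2\,\varphi_s^*\bar g.
\]
This metric equals $\bar g$ outside the collar. Since $\partial_\zeta=(1-s\beta)\partial_z$, the first two derivatives of $\log(|x|\bar w)$ remain small in the coordinate $\zeta$. Hence $\bar g_s$ is PIC for every $s$.

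Second, let $c$ be the mean of $|x|\bar w$ over the collar. By interpolating on the collar, extend $\bar w|_{B'}$ to a PIC conformal factor $\hat w$ on $\bR^n$ which equals $c/|x|$ outside $B''$. Let $\psi$ be a radial cutoff which equals $1$ near $0$ and is supported in $\{|x|<\eta^2\}$. Put
\[
U_1=\bar w+\ve\psi|x|^{-2},\qquad U_2=e^\ell\hat w(e^\ell x).
\]
The factor $|x|^{-2}$ defines a flat metric. By Lemma~\ref{lem:convex}, $U_1^2|dx|^2$ is PIC away from $0$ when $\ve$ is small.

If $\eta$ is small and $\ell$ is large, then $U_2=c/|x|>2U_1$ near $|x|=\eta^2$. Since $U_2\leq C/|x|$, we also have $U_1>2U_2$ on $e^{-\ell}B'$ for large $\ell$. Fix $s_1$ such that $\ell=\ell(s_1)$ has these properties for the whole family.

Let $m$ be a regularized minimum as in Lemma~\ref{lem:convex}, equal to the minimum when the ratio of its arguments lies outside $[\frac12,2]$. Replace $A_1(h)$ on $\{|x|\leq\eta^2\}$ by $m(U_1,U_2)^2|dx|^2$, and pull back by $\varphi_{s_1}$. The result is a smooth PIC metric $w_3^2\,\varphi_{s_1}^*A_1(h)$, and it equals $\bar g$ on $B'$.

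\smallskip\noindent\textbf{Step 3: the formula.}
With $s=vs_1$, define
\[
h^{v,\alpha,\gamma}=w^2\,\varphi_s^*A_v(h),\qquad w=\alpha\,w_{2,s}+(1-\alpha)(\gamma\,w_3+1-\gamma).
\]
By~\eqref{eq:admissible}, each of the factors $w_{2,s}$, $w_3$, $1$ that occurs with a nonzero coefficient defines a PIC metric. So the result is PIC by Lemma~\ref{lem:convex}. Properties (i)--(iii) follow from the construction. For (iv), follow $\bar g_{s'}$ for $0\leq s'\leq s$, and then interpolate linearly from $w_{2,s}$ to $w$.
\end{proof}

\section{Deforming a family along the singular Ricci flow}\label{sec:flatten}

In this section we prove Theorem~\ref{thm:technical}. We first fix the constants, which depend only on $n,b,L$.

By compactness of the pointed models, there are $A'\geq A$ and $\delta'\leq\delta_0$ with the following property.
\begin{quote}
$(*)$ Every $\delta'$-standard point $x$ lies in the interior of a compact simply connected domain. Its boundary, which may be empty, consists of leaves, each of which is the middle sphere of a conformal neck of length $L$ for $\Pi_0(g)$. The domain and the necks lie in $B(x,A'\rho(x))$.
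\end{quote}
We take $\delta'$ small enough for the remark after Proposition~\ref{prop:round} to apply. Fix $A''\gg A'$. Then choose, in this order, $K$ large, $D$ large, $\kappa$ and $c$ small, and $\delta$ small.

We multiply all initial metrics by one large constant. By Theorem~\ref{thm:singular}, we may then assume that $R<c$ at time $0$, and that all points with $R\geq c/4$ or in components of diameter at most $2D$ are $\delta$-standard. Points of the latter kind have $R\geq c(n)D^{-2}\gg c$. Define
\[
\Pi(g)=g+\xi(R)\,(\Pi_0(g)-g),
\]
where $\xi$ is a cutoff with $\xi=0$ for $R\leq c$ and $\xi=1$ for $R\geq2c$. Two subsets of a Riemannian manifold are \textbf{far apart} if, for each point $x$ of either one with $R(x)\geq c/2$, the ball $B(x,A''\rho(x))$ misses the other.

Let $d$ denote the diameter of the component containing a given point. The function $\min\{d,2D\}$ is continuous under the convergence in Theorem~\ref{thm:singular}(ii), because the curvature is bounded at bounded distance. We choose $\kappa<D/6$ so that the following holds.
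\begin{quote}
$(**)$ If a component of $\cM_{t-n}$ has $d\leq D$ and contains a point with $R\leq1$, then by time $t$ it is extinct or has $d<D-3\kappa$.
\end{quote}
This is possible because such a component is close to a member of a compact family of compact models. Its curvature operator has a positive lower bound depending on $D$. The flow preserves this bound and shrinks the component to a round point~\cite{BW}.

\begin{definition}\label{def:flattening}
Let $Z_t=\{R\geq1\}\cup\{d\leq D\}\subset\cM_t$. A \textbf{flattening at time $t$} assigns canonically to each $g\in\cK$ a path $h_u$, $0\leq u\leq1$, of PIC metrics on $\cM^g_t$ such that
\begin{enumerate}[(i)]
\item $h_0=\Pi(g_t)$, and $h_u=h_0$ on $Z_t$ for all $u$;
\item $h_1$ is LCF, and each of its components is Kleinian with systole at least $L$.
\end{enumerate}
Continuity in $g$ refers to the convergence in Theorem~\ref{thm:singular}(ii).
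\end{definition}

\begin{proposition}\label{prop:step}
If $t\geq n$ and there is a flattening at time $t$, then there is one at time $t-n$.
\end{proposition}

\begin{proof}
\textbf{Step 1: making the path constant near the tips.}
The Bryant soliton is conformal to $\bR^n$. Scale the conformal coordinates so that $R=R(\text{tip})/K$ on $\partial B'$. For large $K$, the soliton is then a cap, up to a constant factor.

Let $p\in\cM_t$ be a tip with $a:=R(p)\geq\frac1{16}$ and $d\geq D/2$. A large neighborhood of $p$ is close to the Bryant soliton, and $\bar g=\Pi(g_t)$ is LCF there. The parallel tractor with value $(1,0,0)$ at $p$ defines flat conformal coordinates. We scale them as for the soliton. This gives balls $B'(p)\subset B''(p)$, with coordinates that are canonical up to $O(n)$, in which $\bar g$ is a multiple of a cap. The balls of different tips are disjoint. The function $y=KR/a$ satisfies $y>\frac12$ on $B''(p)$, and $y<2$ on $B''(p)\setminus B'(p)$.

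Choose continuous functions $v=v_1v_2$, $\alpha$, and $\gamma$ of $(a,d)$, with values in $[0,1]$, as follows:
\[
\begin{array}{ll}
v_1=0\text{ if }a\leq\frac1{16}, & v_1=1\text{ if }a\geq\frac1{12};\\[2pt]
\gamma=0\text{ if }a\leq\frac1{12}, & \gamma=1\text{ if }a\geq\frac18;\\[2pt]
\alpha=0\text{ if }a\leq2K\text{ and }d\geq D,\qquad & \alpha=1\text{ if }a\geq3K\text{ or }d\leq D-\kappa;\\[2pt]
v_2=1\text{ if }a\leq3K\text{ and }d\geq D-\kappa,\qquad & v_2=0\text{ if }a\geq4K\text{ or }d\leq D-2\kappa.
\end{array}
\]
If $\alpha>0$, then $B''(p)\subset Z_t$, so $h_u=\bar g$ there. If $\alpha<1$ and $\gamma>0$, then $v=1$. Thus~\eqref{eq:admissible} holds.

For the tips with $a\leq4K$, the pairs $(\bar g,h_u)$ on $B''(p)$ form a compact family, by Theorem~\ref{thm:singular}(ii) and (iii). At each such tip, replace $h_u$ by the path of Proposition~\ref{prop:cap}(iv), followed by $h_u^{v,\alpha,\gamma}$. This operation is canonical, since the tips are nondegenerate and $v$ vanishes at the boundary of the range considered. By Proposition~\ref{prop:cap}(ii), it preserves condition (ii) of Definition~\ref{def:flattening}.

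We again call the new path $h_u$. Let $\Sigma$ be the closure of the set on which it is not constant. Then
\begin{equation}\label{eq:Sigma}
\Sigma\subset\{R\leq8,\ d\geq D-2\kappa\},\qquad \Sigma\cap\operatorname{int}B'(p)=\emptyset\quad\text{whenever }R(p)\geq\tfrac18.
\end{equation}

\smallskip\noindent\textbf{Step 2: a cutoff function.}
On $\cM_t$, define
\[
\chi=\chi_0(d)\,\chi_1(R)\,\Bigl(1-\sum\nolimits_p\omega(R(p))\,\chi_2(y)\,1_{B'(p)}\Bigr).
\]
Here $\chi_0$ increases from $0$ to $1$ on $[D-3\kappa,D-2\kappa]$, and $\chi_1$ decreases from $1$ to $0$ on $[9,10]$. The functions $\omega$ and $\chi_2$ increase from $0$ to $1$ on $[\frac16,\frac14]$ and on $[3,4]$, respectively. The function $\chi$ is smooth, canonical, and compactly supported. We claim the following.
\begin{enumerate}[(a)]
\item The sets $\Sigma$ and $\{\chi<1\}$ are far apart.
\item The worldlines through $\supp\chi$ exist on $[t-n,t]$. At time $t-n$, they are far apart from $Z_{t-n}$.
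\item At all times in $[t-n,t]$, we have $|\nabla^j\chi|\leq\eta R^{j/2}$ for $1\leq j\leq1/\eta$. Here $\eta$ is as small as we wish, provided that $K$ is large.
\end{enumerate}

We have $\chi=\chi_0(d)$ where $R\leq\frac1{2K}$. Near points whose curvature is below a constant $c_1(K)$, it follows that $\chi$ is locally constant and that $R<\frac12$ throughout the time interval. The other points of $\supp\chi$ have $c_1\leq R\leq10$ and $d\geq D/2$. For large $D$ and small $\delta$, the flow near them is close to a shrinking cylinder or a Bryant soliton. So it suffices to check the curvature inequalities, with some room, on these two flows.

On a cylinder, $R$ is constant in space, and $1/R$ increases by $2n/(n-1)$ from time $t$ back to time $t-n$. Hence $R<\frac12$ at time $t-n$, and $\chi$ is constant. Also $\chi=1$ if $\Sigma$ is nonempty.

Now consider a Bryant soliton with tip curvature $a$. If $a\leq\frac16$, then $\chi=\chi_0(d)$ and $R\leq\frac16$. If $a>\frac16$, then $\Sigma$ and $\supp\nabla\chi$ lie in the set $\{R\leq10,\ y\leq4\}$. So does $\supp\chi$, unless $a<\frac14$, in which case $R<\frac14$ everywhere. For large $K$, the flow near this set is close to a shrinking cylinder on parabolic neighborhoods of any given size. This gives (c), and it gives $R<\frac34$ near $\supp\chi$ at time $t-n$. It also gives (a), because $R\leq8$ and $y\leq2$ on $\Sigma$, while $\chi=\chi_0(d)$ where $R\leq9$ and $y\leq3$.

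To finish (b), suppose that a component of $\cM_{t-n}$ with $d\leq D$ meets the worldlines through $\supp\chi$. It then contains a point with $R\leq1$. By $(**)$, we have $\chi_0=0$ on a neighborhood of its image, a contradiction.

\smallskip\noindent\textbf{Step 3: the new path.}
Transport $\chi$ and the tensors $h_u-h_0$ to $\cM_{t-n}$ along worldlines, and extend them by zero. For $0\leq u\leq1$, define a metric on $\cM_{t-n}$ by
\[
g^u(x)=g_{t-n+un\chi(x)}(x).
\]
Where $\chi$ is locally constant, this is a time-slice of the flow. Where it is not, we have $R\leq11$, and (c) shows that $g^u$ is close to a time-slice on large balls at the scale $\rho$. Hence all points at which $g^u$ has $R\geq c$ are $\delta'$-standard, and $\Pi(g^u)$ is defined and PIC.

The new path is $\Pi(g^u)$, followed by
\begin{equation}\label{eq:newpath}
h'_u=\Pi(g^1)+(h_u-h_0).
\end{equation}
By (a) and the locality of $\Pi$, we have $\Pi(g^1)=h_0$ near $\Sigma$. So $h'_u$ equals $h_u$ near $\Sigma$, and equals $\Pi(g^1)$ elsewhere. In particular, it is PIC. By (b), the whole path equals $\Pi(g_{t-n})$ on $Z_{t-n}$.

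\smallskip\noindent\textbf{Step 4: the endpoint.}
We work in $(\cM_{t-n},g^1)$. Let $O$ be the closure of the set of points $x$ with $R(x)\geq c$ for which $B(x,A\rho(x))$ meets $\{\chi<1\}$.

The estimate $|\partial_t\rho^2|\leq C$ shows that $R$ is bounded below on $\{\chi<1\}$ by a constant depending only on $K$ and $D$. This includes the points whose worldlines end before time $t$. If $c$ is small, then $O$ contains $\{\chi<1\}$, and $R\geq2c$ on $B(x,A'\rho(x))$ for each $x\in O$. By (a), these balls miss $\Sigma$. So $h'_1=\Pi_0(g^1)$ on them. Outside $O$, we have $h'_1=h_1$. Thus $h_1'$ is LCF.

Cover $O$ by a locally finite family of the domains in $(*)$, and cut along their boundary leaves. Any two of these leaves are disjoint or equal. A piece whose interior meets $O$ lies in one of the domains, so it is compact and simply connected. Any other piece is isometric to a domain in $(\cM_t,h_1)$ bounded by spheres. Its fundamental group injects, by van Kampen's theorem, so it is Kleinian with systole at least $L$. By Lemma~\ref{lem:combine}, the same holds for $h'_1$.
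\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Put $t_j=jn$. For large $j$ the time-slice $\cM_{t_j}$ is empty, so there is a flattening at time $t_j$. By Proposition~\ref{prop:step}, there is one at time $0$, where $\Pi(g)=g$. Undoing the scaling, we obtain $H$.

Property (i) follows from Theorem~\ref{thm:singular}(i), since all steps are canonical. In the situation of (ii), the flow shrinks the spherical factor, $\Pi$ is the identity, $\chi$ is constant, and there are no tips. This gives (ii).

For (iii), consider any sequence of initial metrics in $\cR_b$ containing unit cylinders of lengths tending to infinity, pointed at the middle. We claim that the flows converge smoothly to the shrinking cylinder, on every compact time interval before its extinction.

Suppose that this holds up to a time at which the cylinder has curvature $C$. By the estimate for $\partial_t\rho^2$, the worldlines in any bounded region continue with bounded curvature for a further time depending only on $C$. A subsequential limit is then a complete flow with bounded curvature. By uniqueness~\cite{CZ2}, it is the shrinking cylinder. Iterating this argument proves the claim.

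We return to the rescaled metrics. Let $j$ be the first index such that the cylinder is extinct or has $R>12$ at time $t_j$. It depends only on $n,b,L$. In the step from $t_j$ to $t_{j-1}$, the worldlines through $\supp\chi$ have $R\leq11$ throughout. So $\chi$ vanishes on any given bounded region of the neck, far out in the sequence, and the flattening at time $t_{j-1}$ is constant there.

At the times $t_i$ with $i<j$, a bounded region of the neck eventually meets no ball $B''(p)$ with $v>0$. On this region, $\chi$ converges subsequentially to a constant. Hence the metrics $\Pi(g^u)$ converge to round cylinders. If the constant is less than $1$, then $h_u-h_0$ vanishes on the region. If it equals $1$, then $\Pi(g^1)-h_0\to0$ there. By~\eqref{eq:newpath} and downward induction on $i$, the whole path is uniformly close to cylinders $dz^2+r^2g_{\bS^{n-1}}$, with $r$ bounded below.

The only choices that depend on $\cK$ are those made in Proposition~\ref{prop:cap}, and they played no role in this argument. This proves (iii).
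\end{proof}

\section{Necks in Kleinian manifolds of large systole}\label{sec:necks}

Let $\Gamma\subset\Mob$ be free of rank $k\geq2$, with positive systole. Let $\Lambda$ be its limit set, and put $\Omega=\bS^n\setminus\Lambda$.

A \textbf{splitting} $e$ is a partition of $\Lambda$ into two nonempty sets which are separated by a round annulus. The convex hulls of these sets have a unique common perpendicular $c_e$. We parametrize it by arclength from its midpoint, and denote its length by $\ell(e)$. The hyperplanes orthogonal to $c_e$ sweep out a conformal neck $A_e\subset\Omega$, with coordinate $|z|<\ell(e)/2$. This is a longest round annulus separating the two sets.

Put $A'_e=\{|z|<\ell(e)/2-5\}$. \emph{The necks $A'_e$ of distinct splittings are disjoint.} Indeed, send a point of $A'_e$ to infinity. The two parts of $\Lambda$ then have Euclidean diameters less than a tenth of their distance. A set has at most one such partition.

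A $\Gamma$-invariant set of splittings with $\ell>10$ is \textbf{complete} if the spheres $\{z=0\}\subset A_e$ cut $\Omega$ into compact pieces. These pieces are spheres with round balls removed. The dual tree is a minimal free $\Gamma$-tree without vertices of valence two. Such a tree has at most $3k-3$ orbits of edges, and valence less than $6k$.

The next lemma uses a well-known argument with graphs of least length; compare~\cite{Wh,KW}.

\begin{lemma}\label{lem:tree}
For each $\lambda>10$ there is $L_0(k,\lambda)$ with the following property. If $\Gamma$ has systole at least $L_0$, then $\Gamma$ is a Schottky group, and the splittings with $\ell>\lambda$ form a complete set.
\end{lemma}

\begin{proof}
Consider equivariant maps to $\bH^{n+1}$, geodesic on edges, from minimal free $\Gamma$-trees without vertices of valence two. Choose one whose total length modulo $\Gamma$ is within $1$ of the infimum.

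Put $s_0=1$ and $s_{i+1}=\lambda+Cs_i$, where $C=C(k)$ is large. One of the intervals $(s_i,s_{i+1}]$, $0\leq i\leq3k-3$, contains no edge length. Call the edges short or long accordingly. If $L_0>3ks_{3k-2}$, then the short edges form finite subtrees with trivial stabilizers. Their images have diameter at most $3ks_i$.

Consider two long edges leaving the same such subtree, which may be a single vertex. Take a point in the first third of one edge, at distance more than $3$ from its origin. This point cannot lie within distance $1$ of the first third of the other edge. Otherwise we could attach the first edge to the second at that place, equivariantly, and save more than $1$ in length. So the two edges diverge after a distance $C'(k)s_i$.

If $C$ is large, the hyperplanes orthogonal to the long edges at distance $Cs_i/2$ from their ends are therefore disjoint, and nested according to the tree. By the ping-pong lemma, $\Gamma$ is a Schottky group. Each long edge defines a splitting with $\ell>\lambda$, and these splittings form a complete set. Any larger invariant set is complete as well.
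\end{proof}

Suppose that $\Gamma$ is the holonomy of a closed Kleinian manifold. The image of the developing map has a compact quotient, which is open in the connected manifold $\Omega/\Gamma$. So the manifold is $\Omega/\Gamma$. In a continuous family of Schottky groups the limit sets move continuously. Hence so do $\ell(e)$ and $A_e$.

To \textbf{graft} along $e$ means to insert a cylinder at $\{z=0\}\subset A_e$, equivariantly.

\begin{lemma}\label{lem:graft}
Grafting along members of a complete set yields Kleinian manifolds, and does not decrease any translation length.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:combine}. The derivative of the translation length of $\gamma$ is a sum over the grafting spheres crossed by one period of its axis. Up to the nonnegative rate of grafting, each term is the inner product of the unit tangent of the axis with the Killing field that translates along the neck. Normalize the sphere to be the unit sphere of $\bR^n$, and the Killing field to be the generator of dilations. If the axis runs from $x_-$ to $x_+$, with $|x_-|<1<|x_+|$, then the inner product is
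\[
\frac{|x_+|^2-|x_-|^2}{|x_+-x_-|^2}>0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:stretch}
Let $\lambda=\lambda(n,k)$ be large, and let $L\geq L_0(k,7\lambda)$. Then every Schottky manifold $\Omega/\Gamma$ of rank $k$ and systole at least $L$ has a canonical PIC metric $g^0$ in its conformal class. There are also canonical Kleinian PIC metrics $g^\tau$, $\tau\geq0$, with the following properties.
\begin{enumerate}[(i)]
\item The translation lengths of $g^\tau$ are nondecreasing in $\tau$.
\item For a compact family of conformal structures, all $g^\tau$ lie in one set $\cR_b$.
\item If $\ell(e)\geq4\lambda$ in the original structure, then the middle of the neck of $e$ is an isometric copy of the unit cylinder $\bS^{n-1}\times[-\tau,\tau]$ for $g^\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each $x\in\bH^{n+1}$ determines a round metric on $\bS^n$. Let $w_x$ be its conformal factor relative to a background metric. In the spirit of Nayatani's metrics~\cite{Na}, we define
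\[
w=\frac1\pi\sum_e\phi(\ell(e))\int_{-\lambda/4}^{\lambda/4}w_{c_e(s)}\,ds,
\]
where $\phi$ increases from $0$ to $1$ on $[\lambda,2\lambda]$.

Fix $e$ with $\ell(e)\geq2\lambda$, and use the cylinder $A_e$ as the background. Then $w_{c_e(s)}=\operatorname{sech}(z-s)$. So on $\{|z|\leq1\}$, the term of $e$ tends smoothly to $1$ as $\lambda\to\infty$.

Among the splittings with $\ell>\lambda$, at most $2(6k)^{j+1}$ are separated from $e$ by exactly $j$ others. Since the necks $A'$ are disjoint, the segments in their terms lie at distance at least $\lambda-5+j(\lambda-10)$ from $c_e(0)$, beyond the ends of $A_e'$. The factor $w_x$ and its derivatives on $\{|z|\leq1\}$ decay exponentially in this distance. Hence the sum of all other terms tends to $0$ in $C^2$ as $\lambda\to\infty$, uniformly in $\Gamma$.

The same estimate shows that the series converges smoothly on compact subsets of $\Omega$. It defines a $\Gamma$-invariant metric, which is PIC by Lemma~\ref{lem:convex}.

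On each neck, interpolate $w$ to $1$ on $\{|z|\leq\frac12\}$, using a cutoff supported in $\{|z|<1\}$ and a weight that increases from $0$ to $1$ for $\ell(e)\in[2\lambda,3\lambda]$. The result $g^0$ is still PIC, because it is close to the cylinder where it has changed.

To define $g^\tau$, replace $dz^2$ on $\{|z|\leq\frac12\}$ by a larger multiple of $dz^2$. Do this so as to add the length $2\tau$, times a weight that increases from $0$ to $1$ for $\ell(e)\in[3\lambda,4\lambda]$. This is a grafting, so (i) follows from Lemma~\ref{lem:graft}. Properties (ii) and (iii) are clear.
\end{proof}

\section{The homotopy equivalence}\label{sec:proof}

We begin with the simply connected pieces.

\begin{proposition}\label{prop:spheres}
Let a finite group $G$ act on a finite union $P$ of copies of $\bS^n$. The inclusion of the $G$-invariant LCF metrics in $\cR(P)$ into the space of all $G$-invariant metrics in $\cR(P)$ is a weak homotopy equivalence.
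\end{proposition}

\begin{proof}
Let $g$ be an LCF metric on $\bS^n$. With $Y$ as in~\eqref{eq:Y}, the vector $T=\int Y\,d\mathrm{vol}$ is timelike, and $q(Y,T)^{-2}g$ has constant curvature. Linear interpolation of conformal factors gives a canonical deformation of the LCF metrics in $\cR(P)$ to round metrics, by Lemma~\ref{lem:convex}. It keeps round metrics round.

Precede this deformation by the map $H$ of Theorem~\ref{thm:technical}. Then any compact family in $\cR(P)$ is deformed to round metrics. By property (i) of that theorem, invariant metrics stay invariant and round metrics stay round. So the space of invariant round metrics, of arbitrary radii, is weakly equivalent to both spaces in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\cR(M)$ is nonempty. Let $\hat M\to M$ be a finite regular cover with torsion-free fundamental group, and let $G$ be its deck group. By the classification of~\cite{CZ,B19,BT}, $\hat M$ is $\bS^n$ or a connected sum of $\bS^{n-1}$-bundles over the circle. So $\pi_1(\hat M)$ is free, of some rank $k$.

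We regard metrics on $M$ as $G$-invariant metrics on $\hat M$. All the constructions below preserve this invariance. Put $L'=|G|L$. If a metric has systole at least $L'$ on $\hat M$, then it has systole at least $L$ on $M$.

For $k=0$, the theorem is Proposition~\ref{prop:spheres}. For $k\geq1$, we must deform a given map
\[
f:(D^m,\partial D^m)\to(\cR(M),\cS_L(M))
\]
into $\cS_L(M)$, through maps of pairs.

If $k=1$, each metric in $\cS_L(M)$ is conformal to a unique quotient of the unit cylinder. By Lemma~\ref{lem:convex}, we may assume that $f|_{\partial D^m}$ consists of such quotients. Apply Theorem~\ref{thm:technical} with $L'$. By its property (ii), the boundary values remain in $\cS_L(M)$. This settles the case $k=1$.

Now let $k\geq2$, and let $\lambda$ and $L$ be as in Proposition~\ref{prop:stretch}. For $s\in\partial D^m$, the number $\ell(e)$ will always refer to the original conformal structure $f(s)$.

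\smallskip\noindent\textbf{Step 1: stretching the necks.}
Deform $f|_{\partial D^m}$ to the metrics $g^0$ by interpolating conformal factors, and then to the metrics $g^\tau$. This homotopy lies in $\cS_L(M)$. Attaching it to $f$ as a collar gives a map $f_\tau$, whose image lies in $\cR_b(\hat M)$ for some $b$ independent of $\tau$.

Put $a_j=L'+2(m-j)$ and $a=a_0+4$. Apply Theorem~\ref{thm:technical} to $f_\tau(D^m)$, with $L'$ in place of $L$. Since $b$ is fixed, we may choose $\tau$ so large that property (iii) applies with $\ve$ as small as we wish. We obtain
\[
H:D^m\times[0,1]\to\cR(M),\qquad H(\cdot,0)=f_\tau,\qquad H(\cdot,1)\in\cS_L(M).
\]
For $s\in\partial D^m$ and $\ell(e)\geq4\lambda$, the metric $H(s,u)$ is nearly a round cylinder on the part $\{|z|\leq a\}$ of the stretched neck of $e$. Here $z$ now denotes arclength for $g^\tau$. It remains to deform the restriction of $H$ to $\partial D^m\times[0,1]$ into $\cS_L(M)$, keeping $u=0$ and $u=1$ fixed.

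\smallskip\noindent\textbf{Step 2: making the necks exact.}
Let $r$ be the area radius of the sphere $\{z=0\}$. By Lemma~\ref{lem:patch}, we can deform $H(s,1)$ through LCF metrics until it equals $dz^2+r^2g_{\bS^{n-1}}$ on $\{|z|\leq a_0+2\}$. We use a cutoff supported in $\{|z|<a\}$, multiplied by a weight that increases from $0$ to $1$ for $\ell(e)\in[4\lambda,5\lambda]$.

These metrics remain close to cylinders on the necks. So they are PIC, and their developing maps on the necks are close to the standard ones. Each such neck therefore contains a conformal neck of length $L'$. By Lemmas~\ref{lem:tree} and~\ref{lem:combine}, the deformation lies in $\cS_L(M)$. We may thus append it to the path $H(s,\cdot)$.

Next, interpolate the whole path linearly to $dz^2+r^2g_{\bS^{n-1}}$ on $\{|z|\leq a_0+1\}$. We use a cutoff supported in $\{|z|<a_0+2\}$, and a weight that increases from $0$ to $1$ for $\ell(e)\in[5\lambda,6\lambda]$. This preserves PIC and does not change the endpoints. Now $H(s,u)$ is exactly a round cylinder, of radius $r\leq2$, on $\{|z|\leq a_0+1\}$ whenever $\ell(e)\geq6\lambda$.

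\smallskip\noindent\textbf{Step 3: flattening the pieces.}
Triangulate $\partial D^m$ finely. For a closed simplex $\Delta$, let $E_\Delta$ be the set of necks with $\ell\geq6\lambda$ throughout $\Delta$. It contains every neck with $\ell>7\lambda$ at some point of $\Delta$, so it is complete. If $\Delta'$ is a face of $\Delta$, then $E_\Delta\subset E_{\Delta'}$.

We make $H$ LCF over the $j$-simplices, by induction on $j$. Before the $j$-th stage, $H$ will be cylindrical on $\{|z|\leq a_j\}$ in each neck of $E_\Delta$, over every simplex $\Delta$.

Let $\Delta$ be a $j$-simplex, and put $Q=\Delta\times[0,1]$. The family is LCF on $\partial Q$. After an equivariant isotopy, the necks of $E_\Delta$ are independent of $q\in Q$. After a reparametrization, the family is LCF near $\partial Q$. Cut along the spheres $\{z=0\}$, and attach rotationally symmetric PIC discs with cylindrical ends of the appropriate radii. This gives a family $h_q$ of invariant PIC metrics on a union $P$ of spheres.

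By Proposition~\ref{prop:spheres}, there is a homotopy $h_{q,t}$ from $h_q$ to an LCF family. We may take it to be stationary for $q$ near $\partial Q$ and for $t$ near $0$. Each attached disc, together with the adjacent half-neck of length $a_j$, is a ball $B''$ on which $h_q$ is a multiple of a cap $\bar g$. We have $h_{q,t}=\bar g$ on $B''$ for $(q,t)$ in a neighborhood of the set
\[
Q_0=(Q\times\{0\})\cup(\partial Q\times[0,1]).
\]
Apply Proposition~\ref{prop:cap} to $h_{q,t}$ with $\gamma=1$. Choose $v=0$ on $Q_0$. Choose $\alpha$ supported in the above neighborhood, with $\alpha=1$ wherever $v<1$.

The result is a homotopy from $h_q$ to an LCF family, relative to $\partial Q$, which is constant on $B'$. The ball $B'$ contains the attached disc and the half-neck of length $a_{j+1}$. So we can remove the discs and glue the necks back together.

Finally, extend this homotopy over the simplices $\Delta''$ of higher dimension, keeping the necks of $E_{\Delta''}$ cylindrical on $\{|z|\leq a_{j+1}\}$. This is possible because $E_{\Delta''}$ is contained in the set of necks of each face, and the metrics in question form a bundle over $\Delta''$.

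At the end of the induction, each metric over $\partial D^m\times[0,1]$ is LCF and has conformal necks of length at least $L'$ that cut $\hat M$ into compact simply connected pieces. By Lemma~\ref{lem:combine}, it lies in $\cS_L(M)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
By Theorem~\ref{thm:main}, Lemma~\ref{lem:convex}, and Proposition~\ref{prop:stretch}, we may replace $\cR(W_k)$ by the space of Kleinian conformal structures with systole at least $L$. The space of their developing maps is a principal $\Mob$-bundle over this space. By Lemma~\ref{lem:tree} and the Ehresmann--Thurston principle, it is also a principal $\Diff^\sharp(W_k)$-bundle over $\Hom_L$. This gives the first assertion of (i).

We next prove the connectivity. Let $T$ be a minimal free $F_k$-tree without vertices of valence two. Each edge of $T$ partitions $\partial F_k$. For $\lambda>10$, let $V_T(\lambda)\subset\Hom_L$ be the set on which all these partitions are splittings with $\ell>\lambda$.

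\smallskip\noindent\textbf{Claim.} \emph{If $m\leq n-1$, then any map $(D^m,\partial D^m)\to(\Hom,V_T(\lambda+10))$ is homotopic, relative to the boundary, to a map into $V_T(\lambda)$.}

\smallskip
Let $Q_T$ be the space of representations together with an equivariant map $T\to\bH^{n+1}$, in which each edge $e$ is a directed geodesic segment of length $t_e\geq0$. The direction is part of the data even if $t_e=0$. We can vary the lengths $t_e$ while keeping the directions at the vertices and the parallel transport fixed. Shrinking them to zero shows that $Q_T\to\Hom$ is equivalent to a bundle whose fiber is a product of $n$-spheres. So this map is $n$-connected.

Let $Q_T^*\subset Q_T$ be the subset on which the outgoing directions at each vertex are distinct. Its complement has codimension $n$. If the angles at the vertices are bounded below and all $t_e$ are large, then the representation lies in $V_T(\lambda)$, by the ping-pong lemma.

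Graft the boundary values along all edges of $T$ by a large amount. This is a homotopy in $V_T(\lambda)$, by Lemma~\ref{lem:graft} and the disjointness of the necks $A'_e$. Choose a base point in $\bH^{n+1}$ for each piece, equivariantly and independently of the amount of grafting. Joining adjacent base points lifts the boundary values to $Q_T^*$, with angles bounded below and all $t_e$ large.

After a homotopy relative to the boundary, the whole disc lifts to $Q_T$. Since $m<n$, general position moves it into $Q_T^*$. Now increase all $t_e$ by a large amount. The boundary stays in $V_T(\lambda)$, and the disc ends there. This proves the claim.

\smallskip
Consider a map $(D^m,\partial D^m)\to(\Hom,\Hom_L)$ with $m\leq n-1$. Put $\lambda_j=20+10(n-j)$. Triangulate $\partial D^m$ finely, and assign to each simplex $\Delta$ the tree $T_\Delta$ of splittings with $\ell>\lambda_0$ throughout $\Delta$. For large $L$, these sets of splittings are complete by Lemma~\ref{lem:tree}. The tree of a simplex is a collapse of the tree of each of its faces.

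The poset of such trees is the spine of outer space, which is contractible~\cite{CV}. By simplicial approximation, after subdividing, the assignment extends to a triangulation of $D^m$ with the same property. By the claim and induction on $j$, we can deform each interior $j$-simplex $\Delta$ into $V_{T_\Delta}(\lambda_j)$. Thus $\pi_m(\Hom,\Hom_L)=0$, which proves (i).

For (ii), let $\mathcal B$ be the classifying space for fibrations with fiber a wedge of $k$ circles, equipped with a fiberwise orientable vector bundle of rank $n+1$. The manifolds $\bH^{n+1}/\Gamma$, with their tangent bundles, define a map
\[
\cR(W_k)\hq\Diff(W_k)\to\mathcal B
\]
over $B\Out(F_k)$. On the fibers, it is the map $\Hom_L\hq\Mob\to\Hom\hq\Mob$. So it is $(n-1)$-connected by (i). The space $\Hom\hq\Mob\simeq SO(n+1)^k\hq O(n+1)$ is connected, with fundamental group $(\mathbb Z/2)^{k+1}$. The trivial vector bundle defines a section of $\mathcal B\to B\Out(F_k)$. These facts give (ii).

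The first assertion of (iii) follows from (ii). For the second, recall that $\Diff(W_k)$ acts properly on $\cR(W_k)$, with slices~\cite{Eb}. Its stabilizers have finite image in $\Out(F_k)$, and finite subgroups have contractible fixed sets in the spine~\cite{KV}. So there is an equivariant map from $\cR(W_k)$ to the spine. The quotient of the spine has the rational cohomology of $\Out(F_k)$. Hence the classes in (ii) are pulled back from $\cR(W_k)/\Diff(W_k)$. Since $H^4(\Out(F_4);\bQ)\neq0$~\cite{CoV}, this space is not contractible for $k=4$ and $n\geq5$.
\end{proof}

\end{document}
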